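\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}

\title{Deterministic Minimum $k$-Cut in $\tO(m^{(k-1)/2})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Henzinger, Li, Rao and Wang~\cite{HLRW24} showed how to find a minimum cut of a weighted graph deterministically in near-linear time. For cuts into a fixed number $k\ge3$ of parts, the best previous bound, randomized or deterministic, is $\tO(n^{k-1})$~\cite{Vau26}, even for graphs with $O(n)$ edges. We give a deterministic algorithm with running time $\tO(m^{(k-1)/2})$. This halves the exponent on sparse graphs, is polynomially faster whenever $m\le n^{2-\Omega(1)}$, and extends deterministic near-linear time from two parts to three.

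The main ingredient is a structural theorem. Tree packing describes a minimum $k$-cut by about $2k$ tree edges. We show that $k-1$ sets from laminar families suffice, unless the cut consists of $k$ arcs of a known cyclic order or part of it can be enumerated cheaply. The search for the cut then becomes a depth problem for $\tO(m)$ boxes in dimension $k-1$. We also construct, deterministically and in near-linear time, a skeleton that preserves all cuts within any constant factor of the minimum.
\end{abstract}

\section{Introduction}

A minimum $k$-cut of a weighted graph with $n$ vertices and $m$ edges is a lightest set of edges whose removal leaves at least $k$ components. For $k=2$, Karger~\cite{Kar00} gave a randomized near-linear time algorithm. Deterministic algorithms followed much later: near-linear time for simple graphs by Kawarabayashi and Thorup~\cite{KT19}, almost-linear time for weighted graphs by Li~\cite{Li21}, and near-linear time for weighted graphs by Henzinger, Li, Rao and Wang~\cite{HLRW24}.

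The three algorithms for weighted graphs finish in the same way. They find a tree that crosses a minimum cut at most twice, and then search the $n^2$ pairs of tree edges in $\tO(m)$ time. On a sparse graph this is the square root of the cost of enumeration. It is natural to ask whether such a saving is special to two parts.

Goldschmidt and Hochbaum~\cite{GH94} showed that the problem is polynomial for fixed $k$. Karger and Stein~\cite{KS96} obtained $\tO(n^{2k-2})$ by random contraction, and tree packing gives comparable deterministic bounds~\cite{Tho08,CQX20}. After several improvements~\cite{GLL18,GLL19,Li19}, Gupta, Harris, Lee and Li~\cite{GHLL22} proved that there are $O(n^k)$ minimum $k$-cuts and listed them in randomized time $\tO(n^k)$. Li and Vaughn~\cite{LV26} then obtained randomized time $\tO(mn^{k-2})$, and Vaughn~\cite{Vau26} obtained deterministic time $\tO(n^{k-1})$. For weighted graphs, none of these bounds is below $n^{k-1}$, however sparse the graph is.

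We show that the square-root saving is available for every $k$.

\begin{theorem}\label{thm:main}
For every fixed $k\ge3$, a minimum $k$-cut of a connected undirected graph with $m$ edges and polynomially bounded positive integer weights can be found deterministically in $\tO(m^{(k-1)/2})$ time.
\end{theorem}

For $k=3,4,5$, the bounds $n^2,n^3,n^4$ become $m,m^{3/2},m^2$. For $m=\Theta(n^2)$ we match~\cite{Vau26}. The polylogarithmic factors depend on $k$, and we have not tried to keep them small.

A smaller exponent would require beating exhaustive search for cliques. Maximum-weight $(k-1)$-clique on $N$ vertices reduces to minimum $k$-cut with $O(N^2)$ edges (see~\cite{GLL18,GHLL22}), so our bound corresponds to $N^{k-1}$. Alman and Vassilevska Williams~\cite{AV26} recently improved on $N^{k-1}$ for $k\ge4$ by algebraic methods, so we do not claim that Theorem~\ref{thm:main} is optimal for these $k$.

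\subsection{Our techniques and related work}

View a choice of $d$ edges of a spanning tree as a point of $[n]^d$. With a heavy-path numbering, the choices that cut a given graph edge form polylogarithmically many boxes. For $d=2$ this underlies the algorithm of Bhardwaj, Molina Lovett and Sandlund~\cite{BLS20}. For general $d$, the best point can be found in $\tO(m^{d/2})$ time by the methods developed for Klee's measure problem~\cite{OY91,Cha13}. Tree packing only guarantees $d\le2k-3$~\cite{CQX20}, so our task is to halve the dimension. Li~\cite{Li19} obtains trees with $k-1$ crossing edges, but he enumerates about $n^k$ trees to do so.

Two examples show what to expect. In a clique, the optimum removes $k-1$ vertices. Each has about two tree edges, but these edges are determined by the vertex, so there are only $k-1$ degrees of freedom. In a cycle there really are $k$ degrees of freedom.

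Let $\theta$ be slightly less than $1/k$ times the optimum value, and call a $2$-cut \emph{light} if its weight is below $2\theta$. If there are no light cuts, tree packing already gives $d\le k$. There are only $O(n)$ light cuts~\cite{GHLL22}. We use this bound to give each one a boundary edge, its \emph{handle}, which essentially avoids the optimum unless the light cut is a union of sides of the optimum. We then repeatedly take a minimal light set, pack trees inside it, and contract it along with its handle. Building a tree from the bottom up along small cuts is familiar from work on the traveling salesman problem~\cite{KKO20}. A contracted set that is a union of sides costs one dimension, whatever its degree in the tree. The remaining edges of the optimum cost one dimension per $\theta$ units of weight.

This gives dimension $k-1$ except in two situations. In the first, two of the contracted sets share boundary edges in a way that is possible for only $\tO(n)$ pairs. We enumerate the pair and lower $k$ by two. In the second, the sides are arcs of a cyclic order that we can find. We then remove one dimension using the sparse Monge multiplication of Gawrychowski, Gorbachev and Kociumaka~\cite{GGK25}.

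The construction takes place in an unweighted skeleton in which the optimum has polylogarithmically many edges. The skeleton of~\cite{HLRW24} preserves minimum cuts, and Vaughn~\cite{Vau26} adapts it to the near-minimum cuts needed for $k\le4$. We need all cuts up to $2k^2$ times the minimum. We obtain them by applying the strong partition lemma of~\cite{HLRW24} to graphs derived from Euler tours of a tree packing. Each level is compared directly with the input graph, so errors do not compound over the levels. The final rounding follows~\cite{Li21,HLRW24}. Our initial branching on the skeleton edges of a minimum cut is also used in~\cite{Vau26} for $k=4$.

\section{Preliminaries}

Let $G=(V,E,w)$ be connected, with $n\ge k$ vertices and $m$ edges. Throughout, $k$ is a constant and all algorithms are deterministic. The notation $\tO$ hides polylogarithmic factors in the size of the original input.

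\paragraph{Cuts.} A \emph{cut} is a set $\emptyset\ne X\subsetneq V$, identified with its complement when we count cuts. A \emph{$k$-cut} is a partition of $V$ into at least $k$ parts, called \emph{sides}. We write $\partial_GX$ and $\partial_GP$ for the edges crossing a cut $X$ or a partition $P$, and drop the subscript when the graph is clear. The minimum weights of a cut and of a $k$-cut are $\lambda$ and $\lambda_k$. A minimum $k$-cut $P$ has exactly $k$ sides. A cut is \emph{aligned} with $P$ if it is a union of sides.

\begin{fact}\label{fact:parts}
(a) Every $(k+1)$-cut has weight at least $(1+k^{-2})\lambda_k$.
(b) Suppose that each of the cuts $X_1,\dots,X_j$ separates a pair of vertices that no later cut in the list separates. Then their common refinement has at least $j+1$ parts.
\end{fact}
\begin{proof}
For (a), coarsen to $k+1$ parts and merge the two parts joined by the most weight. This removes at least a $k^{-2}$ fraction of the weight and leaves a $k$-cut. For (b), refine by the cuts in reverse order.
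\end{proof}

\paragraph{Trees.} Trees on $V$ need not be subgraphs of $G$. In a rooted tree $T$, the set of descendants of a non-root vertex $v$, including $v$, is a \emph{rooted subtree}. We write $T_v$ for the descendants of any vertex $v$. We use heavy-path decompositions, in which every path meets $O(\log n)$ heavy paths. The \emph{light depth} of a vertex is the number of non-heavy edges above it. A laminar family forms a forest under containment, and we call the heavy paths of that forest \emph{chains}.

\paragraph{Guessing.} To \emph{guess} an object is to try all of $\tO(1)$ possibilities. A run makes $O(1)$ guesses. We analyze the run with the right guesses. Any other run is dropped if it exceeds the same time or output bounds, or if a subroutine fails. Every candidate solution is checked to be a $k$-cut. The following standard hashing argument~\cite{FKS84} lets us guess sets and functions.

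\begin{fact}\label{fact:hash}
Let $s$ be a constant, $\Gamma\ni0$ a set of constant size, $M\le n^{O(1)}$ and $K=\tO(1)$. There is an explicit family of $\tO(1)$ functions $[M]\to\Gamma$ with the following property. For disjoint $A,Z\subseteq[M]$ with $|A|\le s$ and $|Z|\le K$, every map $A\to\Gamma$ extends to a member of the family that vanishes on $Z$.
\end{fact}
\begin{proof}
One of the first $s(s+K)\lceil\log_2M\rceil+1$ primes divides no nonzero difference $a-b$ with $a\in A$ and $b\in A\cup Z$. Take all functions that depend only on the residue modulo one of these primes and are nonzero on at most $s$ residues.
\end{proof}

\paragraph{Tools.} Besides the $\tO(m)$-time minimum cut algorithm of~\cite{HLRW24}, we use the following results. Others are stated where they are needed.

\begin{theorem}[\cite{GHLL22}]\label{thm:ghll}
A connected graph with $N\ge k$ vertices has at most $k^{O(k)}N$ cuts of weight less than $2\lambda_k/k$.
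\end{theorem}

\begin{theorem}[\cite{Gab95}]\label{thm:gabow}
Let $H$ be a $\kappa$-edge-connected unweighted multigraph with a root $r$. In $\tO(\kappa|E(H)|)$ time one can find $\kappa$ spanning trees such that each edge is in at most two of them, and each cut $X\not\ni r$ induces a connected subgraph in all but at most $|\partial_HX|-\kappa$ of them.
\end{theorem}

Gabow's algorithm finds $\kappa$ arc-disjoint spanning trees, in the undirected sense, of the bidirected graph, with total in-degree $\kappa$ at every vertex other than $r$. The last assertion follows because the trees together have at least $\kappa|X|-|\partial_HX|$ edges inside $X$, and each has at most $|X|-1$.

\begin{theorem}[Weighted depth~\cite{OY91,Cha13}]\label{thm:depth}
Given $N$ weighted axis-parallel boxes in an integer grid of fixed dimension $d\ge2$, a grid point that minimizes or maximizes the total weight of the boxes containing it can be found in $\tO(N^{d/2})$ time.
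\end{theorem}

Weights of either sign are allowed, since the complement of a box is a disjoint union of at most $2d$ boxes.

\section{Overview of the algorithm}

We state four lemmas and derive Theorem~\ref{thm:main} from them. The first provides the skeleton and is proved in Section~\ref{sec:sparsifier}.

\begin{lemma}[Skeleton]\label{lem:skeleton}
Fix an integer $\alpha\ge1$ and $0<\eps<1$. In $\tO(m)$ time one can compute an unweighted multigraph $H$ on $V$ with $\tO(m)$ edges and a number $W$ with $\eps^{-2}\le\lambda/W=\tO(1)$ such that, for every cut $X$,
\begin{enumerate}
\item $W|\partial_HX|\ge(1-\eps)\min\{w(\partial_GX),\alpha\lambda\}$, and
\item $W|\partial_HX|\le(1+\eps)\,w(\partial_GX)$ if $w(\partial_GX)\le\alpha\lambda$.
\end{enumerate}
\end{lemma}

The graph $H$ need not be a subgraph of $G$. We always take $\alpha=2k^2$ and $\eps=1/(100k^3)$.

\begin{claim}\label{clm:skeleton}
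Suppose $\lambda_k\le k^2\lambda$. Let $P$ be a minimum $k$-cut and $D=\lambda_k/W$. Then $|\partial_HP|\le(1+\eps)D$, every partition $Q$ satisfies $|\partial_HQ|\ge(1-\eps)\min\{w(\partial_GQ)/W,\,2D\}$, and every side of $P$ induces a connected subgraph of $H$.
\end{claim}
\begin{proof}
The inequalities follow by applying Lemma~\ref{lem:skeleton} to each side, since $\alpha\lambda\ge2\lambda_k$. If a side were disconnected in $H$, some $(k+1)$-cut would have at most $(1+\eps)D$ edges in $H$. By Fact~\ref{fact:parts}(a) it has at least $(1-\eps)(1+k^{-2})D$ edges, which is more.
\end{proof}

\begin{definition}[Frame]
A \emph{frame} is a rooted tree $T$ on $V$ together with a laminar family $\cL$ of cuts. Every $X\in\cL$ avoids the root, is connected in $T$, satisfies $|\partial_TX|\le12k^3$, and is represented by $\partial_TX$. A partition $P$ into $k$ parts is \emph{generated} by the frame if
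\[\partial_TP=\partial_TX_1\cup\dots\cup\partial_TX_{k-1},\]
where each $X_i$ is a member of $\cL$ or a rooted subtree of $T$. Repetitions are allowed.
\end{definition}

\begin{definition}[Tame cut]
A minimum $k$-cut is \emph{tame} if $\lambda\ge\lambda_k/(k-1)$ and any two of its sides are joined by weight at most $2\lambda_k/(k+1)$.
\end{definition}

The next lemma is our main contribution. It is proved in Sections~\ref{sec:light} and~\ref{sec:structure}.

\begin{lemma}[Structure lemma]\label{lem:structure}
One can compute $\tO(1)$ frames, $\tO(1)$ cyclic orders of $V$ and, if $k\ge5$, a list of $\tO(n)$ pairs of distinct cuts, such that every tame minimum $k$-cut $P$ satisfies one of the following.
\begin{enumerate}
\item $P$ is generated by one of the frames.
\item All sides of $P$ are arcs of one of the cyclic orders.
\item $k\ge5$, and both cuts of some listed pair are aligned with $P$.
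\end{enumerate}
The running time is $\tO(m)$ for $k\le4$ and $\tO(mn)$ for $k\ge5$.
\end{lemma}

The first two outcomes are handled in Section~\ref{sec:search}.

\begin{lemma}[Searching a frame]\label{lem:frame}
Given a frame that generates a minimum $k$-cut, one can find a minimum $k$-cut in $\tO(m^{(k-1)/2})$ time.
\end{lemma}

\begin{lemma}[Searching a cyclic order]\label{lem:arcs}
Given a cyclic order of $V$, a lightest partition into $k$ arcs can be found in $\tO(m^{(k-1)/2})$ time.
\end{lemma}

To \emph{complete} a collection of cuts, delete their boundary edges, leaving $q$ components. If $q\ge k$, these edges are a candidate solution. Otherwise choose a vertex from each component, identify the chosen vertices, and add to the deleted edges a recursively computed minimum $(k-q+1)$-cut. The identification lowers the number of components of every spanning subgraph by exactly $q-1$. Hence the candidate is a $k$-cut, and it is optimal if all the given cuts are aligned with one minimum $k$-cut.

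For $k=2$ we use~\cite{HLRW24}. For $k\ge3$ the algorithm is as follows, where graphs with fewer than $k$ vertices are discarded.
\begin{enumerate}
\item Let $\cG_0=\{G\}$.
\item For $i=1,\dots,k-1$ and each $G'\in\cG_{i-1}$:
\begin{enumerate}
\item Compute a minimum cut $X$ of $G'$ and complete it.
\item Compute a skeleton $H$ of $G'$. For each edge of $\partial_HX$, add to $\cG_i$ the graph obtained from $G'$ by identifying the ends of that edge.
\end{enumerate}
\item Apply Lemma~\ref{lem:structure} to each graph in $\cG_{k-1}$. Search every frame and every cyclic order, and complete every pair.
\item Return the lightest candidate.
\end{enumerate}

\begin{lemma}[Reduction to tame cuts]\label{lem:tame}
Let $P$ be a minimum $k$-cut of $G$. Either Step 2 finds an optimal candidate, or $P$ is a tame minimum $k$-cut of a graph in $\cG_{k-1}$.
\end{lemma}
\begin{proof}
Suppose that Step 2 finds no optimal candidate. We choose graphs $G_i\in\cG_i$ in which $P$ survives, and so remains minimum. The minimum cut $X_i$ computed in $G_{i-1}$ is not aligned with $P$. Refining $P$ by $X_i$ and applying Fact~\ref{fact:parts}(a) gives $w(\partial X_i)\ge\lambda_k/k^2$, so Claim~\ref{clm:skeleton} applies to $G_{i-1}$. Since $X_i$ splits a side, some skeleton edge crossing $X_i$ has both ends in that side. Identifying these ends gives $G_i$.

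Let $\lambda'$ be the minimum cut value of $G_{k-1}$. Every $X_i$ has weight at most $\lambda'$. By Fact~\ref{fact:parts}(b), the common refinement of the $X_i$ in $G$ is a $k$-cut. Thus $\lambda_k\le(k-1)\lambda'$.

Now merge two sides of $P$ that are joined by weight $\ell$. Refining the result by $X_1$ gives a $k$-cut of $G$, so $\ell\le\lambda'$. The merged partition has $k-1$ sides, each of boundary weight at least $\lambda'$. Therefore $\lambda_k-\ell\ge(k-1)\ell/2$, that is, $\ell\le2\lambda_k/(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness follows from Lemmas~\ref{lem:structure}--\ref{lem:tame}. We bound the time by induction on $k$. A minimum cut has $\tO(1)$ skeleton edges, so each $\cG_i$ has $\tO(1)$ members. Step 2 thus takes $\tO(m)$ time, apart from $\tO(1)$ recursive calls with parameter at most $k-1$. Apart from completions, Step 3 takes $\tO(m^{(k-1)/2})$ time. Pairs occur only when $k\ge5$. Deleting the boundaries of two distinct cuts leaves at least three components, so the pairs lead to $\tO(n)$ calls with parameter at most $k-2$. Their total cost is $\tO(n\cdot m^{(k-3)/2})=\tO(m^{(k-1)/2})$.
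\end{proof}

\section{Light cuts and their handles}\label{sec:light}

In this section and the next, fix a tame minimum $k$-cut $P$ of $G$. We work in the skeleton $H$, and $\partial$ means $\partial_H$. Put $C=\partial P$, $D=\lambda_k/W$ and $\eta=5\eps k=1/(20k^2)$. We have $k\eps^{-2}/2\le D=\tO(1)$, so we can guess an integer $\theta$ with
\[(1-3\eps)D\le k\theta<(1-2\eps)D.\]
Then $\eps\theta\ge16$ and $\theta=\tO(1)$. We use only the following properties of $H$.
\begin{enumerate}
\item[(H1)] Every $k$-cut has more than $(1+\eps)k\theta$ edges.
\item[(H2)] $|C|\le(k+\eta)\theta$.
\item[(H3)] Every cut has more than $k\theta/(k-1)$ edges.
\item[(H4)] Every side of $P$ is connected. Hence every non-aligned cut has a boundary edge outside $C$.
\item[(H5)] Any two sides of $P$ are joined by at most $(2-1/k)\theta$ edges.
\end{enumerate}
The first four follow directly from Claim~\ref{clm:skeleton} and tameness. For (H5), apply the claim to $P$ and to the partition in which the two sides are merged. The difference is at most $(\frac2{k+1}+2\eps)D\le(2-1/k)\theta$.

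Fix a root $r$, and represent each cut by its side avoiding $r$. A cut $X$ is \emph{light} if $|\partial X|<2\theta$. Let $\cF$ be the family of light cuts. By (H1) and Theorem~\ref{thm:ghll}, there is an integer constant $c\ge2^k$ such that every contraction of $H$ with $N$ vertices has at most $cN$ light cuts.

\begin{lemma}\label{lem:list}
The light cuts, with their cardinalities and boundary edges, can be listed in $\tO(m)$ time for $k\le4$ and in $\tO(mn)$ time for $k\ge5$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:gabow} with $\kappa=\lceil k\theta/(k-1)\rceil$. On average over the trees, a light cut has fewer than $4(k-1)/k$ tree edges. So some tree crosses it at most twice if $k\le4$, and at most three times in general.

For each tree, number its edges so that every tree path is a union of $O(\log n)$ intervals. A nonempty set of tree edges is the tree boundary of a unique cut. An edge of $H$ crosses that cut exactly when its tree path contains an odd number of the chosen edges. Thus the size of the cut given by a pair $(e,f)$ is a sum of $\tO(m)$ rectangle indicators. A sweep with a segment tree lists the pairs $e<f$ of value below $2\theta$ in $\tO(m)$ time, plus $O(\log n)$ per listed pair. Single edges are handled in the same way. For triples we perform one sweep for each choice of the third edge. Each tree yields $O(n)$ cuts.

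A listed cut is a union of $O(1)$ preorder intervals, so range reporting gives its boundary in $\tO(1)$ time. We remove duplicates by comparing boundaries.
\end{proof}

\begin{lemma}\label{lem:few}
For every edge set $B$ with $|B|\le2k\theta$, only $O(1)$ light cuts $X$ satisfy $|\partial X\setminus B|\le\theta$.
\end{lemma}
\begin{proof}
By Markov's inequality and averaging, one of the trees in the previous proof crosses at least half of these cuts at most $8$ times. Consider only those cuts. List the $2|B|$ ends of the edges of $B$, with multiplicity, in the preorder of this tree. Divide the list into $O(1)$ consecutive blocks of size at most $\eps\theta/16$.

The \emph{type} of a cut records, for each block, whether the block is inside the cut, outside it, or mixed. There are $O(1)$ types. Membership in a cut changes at most $16$ times along the list, so at most $16$ blocks are mixed. Fix a type, and let $B'$ be the edges of $B$ with an end in a mixed block. Then $|B'|\le\eps\theta$, and the boundaries of all cuts of this type agree on $B\setminus B'$.

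Suppose that more than $2^k$ cuts have this type, and let $X_0$ be one of them. The sets $X\mathbin\triangle X_0$, for the other cuts $X$ of this type, are at least $2^k$ distinct cuts. A partition into fewer than $k$ parts has fewer than $2^k$ unions of parts. We can therefore choose $X_1,\dots,X_{k-1}$ greedily so that the common refinement of the sets $X_i\mathbin\triangle X_0$ is a $k$-cut. Since $\partial(X_i\mathbin\triangle X_0)=\partial X_i\mathbin\triangle\partial X_0$, its edges lie in
\[B'\cup\bigcup_{i=0}^{k-1}(\partial X_i\setminus B).\]
This set has at most $\eps\theta+k\theta$ edges, contradicting (H1).
\end{proof}

\begin{lemma}\label{lem:lists}
Let $g=\lceil\theta/(4c)\rceil$. Given $\cF$, in $\tO(m)$ time one can assign to each $X\in\cF$ a list of $g$ distinct edges of $\partial X$, so that every edge is on at most $8c$ lists.
\end{lemma}
\begin{proof}
Consider a nonempty subfamily $\cF'\subseteq\cF$, and contract all edges that cross no member of $\cF'$. The result has at least $|\cF'|/c$ vertices, and by (H3) at least $\theta|\cF'|/(2c)$ edges. There are fewer than $2\theta|\cF'|$ incidences between these edges and the cuts of $\cF'$. Hence fewer than $\theta|\cF'|/(4c)$ edges cross more than $8c$ cuts. At least $\theta|\cF'|/(4c)$ edges therefore cross between $1$ and $8c$ cuts, and some $X\in\cF'$ has $g$ such edges.

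Starting with $\cF'=\cF$, assign these edges to $X$, remove $X$, and repeat. When an edge is first assigned, it crosses at most $8c$ remaining cuts, so it ends on at most $8c$ lists. With a counter for each edge and each cut, the time is $\tO(m+\theta|\cF|)=\tO(m)$.
\end{proof}

By averaging, there is an index $j\le g$ such that the $j$th listed edge is in $C$ for at most $8c|C|/g=O(1)$ light cuts. Guess $j$, and call the $j$th edge of $X$ its \emph{handle} $h(X)$.

Call a light cut $X$ \emph{exceptional} if it is not aligned and either $h(X)\in C$ or $|\partial X\setminus C|\le\theta$. By the choice of $j$ and Lemma~\ref{lem:few}, there are $O(1)$ exceptional cuts. By (H4), each has a boundary edge outside $C$. Using Fact~\ref{fact:hash}, guess an edge set $R$ that contains one such edge for each exceptional cut and is disjoint from $C$. We record the consequence.

\begin{claim}\label{clm:R}
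If $X$ is light and non-aligned and $\partial X\cap R=\emptyset$, then $h(X)\notin C$ and $|\partial X\setminus C|>\theta$.
\end{claim}

\section{From light cuts to frames and cyclic orders}\label{sec:structure}

We now prove Lemma~\ref{lem:structure}. There are two cases, and the algorithm carries out the construction for both.

\subsection{Some aligned cut is light}

\paragraph{Building the trees.} We grow $2\theta$ forests in $H$. They always have the same components, which we call \emph{nodes}. Initially each forest is a spanning forest of $(V,R)$. A light cut is \emph{alive} if it is a union of nodes. Scan $\cF$ in order of increasing cardinality. If the current cut $X$ is alive, \emph{select} it and do the following.
\begin{enumerate}
\item Add to each forest a spanning tree on the nodes inside $X$, using each edge in at most two forests.
\item Add $h(X)$ to every forest.
\end{enumerate}

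To perform the first step, contract each node inside $X$, and contract $V\setminus X$ to a root. No smaller light cut is still alive. So every nonempty proper subset of the nodes of $X$ has at least $2\theta$ boundary edges. Add parallel copies of a boundary edge until $X$ has exactly $2\theta$ boundary edges. The resulting graph is $2\theta$-edge-connected. All $2\theta$ trees given by Theorem~\ref{thm:gabow} are connected on $X$, and we use their restrictions to $X$.

After the scan no light cut is alive. If more than one node remains, the graph on the nodes is $2\theta$-edge-connected, and Theorem~\ref{thm:gabow} completes the forests to spanning trees.

Let $\cL$ be the family of selected sets. Each is connected in every tree. The family is laminar, because each selected set is contained in a node from then on. An edge that is neither in $R$ nor the handle of a selected set lies in at most two trees, since it is eligible in at most one packing.

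A cut is alive exactly when none of its boundary edges lies inside a node, which we test by union--find. We find the nodes and edges inside a selected set by graph search, discarding loops. These edges become loops afterwards. The construction therefore takes $\tO(m)$ time.

For each tree $T$, we output the frame formed by $T$ and the members of $\cL$ that have at most $12k^3$ boundary edges in $T$.

\begin{claim}\label{clm:selected}
Some aligned set is selected.
\end{claim}
\begin{proof}
Since $R\cap C=\emptyset$, an aligned light cut is alive at the start. No light cut is alive at the end. So it suffices to show that selecting a non-aligned set $X$ leaves some aligned light cut alive, provided that one such cut $Z$ was alive before.

By Claim~\ref{clm:R}, $h(X)\notin C$. Hence an aligned alive cut stays alive if it contains $X$ or is disjoint from $X$. Suppose that $Z$ does neither. Then $X\cap Z$ and $X\setminus Z$ are nonempty proper subsets of $X$ and unions of nodes, so both have at least $2\theta$ boundary edges. In particular $Z\ne X\cap Z$. Submodularity and posimodularity give
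\begin{align*}
|\partial(Z\cup X)|&\le|\partial Z|+|\partial X|-|\partial(X\cap Z)|<2\theta,\\
|\partial(Z\setminus X)|&\le|\partial Z|+|\partial X|-|\partial(X\setminus Z)|<2\theta.
\end{align*}
Thus $Z\cup X$ and $Z\setminus X$ are light and alive.

Recall that $\partial Z\subseteq C$. An edge of $\partial(Z\cup X)\setminus C$ therefore lies in $\partial X$ and has both ends outside $Z$. An edge of $\partial(Z\setminus X)\setminus C$ lies in $\partial X$ and has both ends inside $Z$. As $|\partial X|<2\theta$, one of the two cuts has fewer than $\theta$ boundary edges outside $C$. By Claim~\ref{clm:R}, that cut is aligned. It contains $X$ or is disjoint from $X$, so it stays alive.
\end{proof}

\paragraph{Linked pairs.} Decompose $\cL$ into chains. Along a chain $X^1\subset X^2\subset\cdots$, the indices $i$ for which a given edge lies in $\partial X^i$ form an interval. Order the boundary edges of the chain by the start of this interval, breaking ties in a fixed way. For a set $X$ on the chain, let $Y(X)$ be the last $\theta$ edges of $\partial X$ in this order. They exist by (H3). Distinct sets $X,X'\in\cL$ are \emph{linked} if $Y(X)$ meets $\partial X'$ or $Y(X')$ meets $\partial X$.

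\begin{claim}\label{clm:linked}
There are $\tO(n)$ linked pairs, and they can be listed in $\tO(m)$ time.
\end{claim}
\begin{proof}
Fix an edge $e$ and a chain, and let $i_0$ be the first index with $e\in\partial X^{i_0}$. Suppose $e\in Y(X^i)$. Every edge of $\partial X^i\setminus Y(X^i)$ precedes $e$, so its interval starts no later than $i_0$ and contains $i\ge i_0$. It therefore lies in $\partial X^{i_0}$. Thus $|\partial X^i\setminus\partial X^{i_0}|\le\theta$. By Lemma~\ref{lem:few}, this holds for only $O(1)$ indices $i$.

The sets containing an end of $e$ lie on $O(\log n)$ chains. Hence $e$ belongs to $O(\log n)$ sets $Y(X)$ in total. We list the linked pairs by looking up each of the $\tO(n)$ boundary edges of the members of $\cL$.
\end{proof}

If $k\ge5$, we output all linked pairs.

\paragraph{Counting generators.} Let $X_1,\dots,X_a$ be the selected aligned sets, in order of selection, and let $C_0=\bigcup_i\partial X_i\subseteq C$. The ends of $h(X_i)$ are separated by $X_i$ and by no later selected set. By Fact~\ref{fact:parts}(b), the common refinement of the $X_i$ has at least $a+1$ parts. It is a coarsening of $P$, so together with Claim~\ref{clm:selected} we have $1\le a\le k-1$.

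\begin{claim}\label{clm:count}
Either outcome 3 of Lemma~\ref{lem:structure} holds, or $|C\setminus C_0|\le(k-a-\frac1{2k})\theta$.
\end{claim}
\begin{proof}
If $a=k-1$, then $C_0=C$. If $a=k-2$, then all edges of $C\setminus C_0$ join the same two sides, and (H5) applies. Now suppose $a\le k-3$. If two of the $X_i$ are linked, then $a\ge2$, so $k\ge5$ and outcome 3 holds. Otherwise the sets $\partial X_1,Y(X_2),\dots,Y(X_a)$ are pairwise disjoint. By (H2) and (H3),
\[|C\setminus C_0|\le\Bigl(k+\eta-\frac k{k-1}-(a-1)\Bigr)\theta\le\Bigl(k-a-\frac1{2k}\Bigr)\theta.\qedhere\]
\end{proof}

Assume the inequality of Claim~\ref{clm:count}. An edge of $C\setminus C_0$ is not in $R$. By Claim~\ref{clm:R} and the definition of $C_0$, it is not the handle of a selected set either. It therefore lies in at most two of the $2\theta$ trees. By Markov's inequality, at least a $1/(2k^2)$ fraction of the trees contain at most $k-a-1$ edges of $C\setminus C_0$. The average of $|T\cap C|$ is at most $a+|C|/\theta\le3k$, so at most a $1/(4k^2)$ fraction of the trees have $|T\cap C|>12k^3$.

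Choose a tree $T$ with at most $k-a-1$ edges of $C\setminus C_0$ and at most $12k^3$ edges of $C$. All the $X_i$ belong to its frame. The set $\partial_TP=T\cap C$ is the union of the $a$ sets $\partial_TX_i$ and at most $k-a-1$ further edges. Each further edge is the boundary of a rooted subtree. So the frame generates $P$, which is outcome 1.

\subsection{No aligned cut is light}

Contract $R$ and the handles of all light cuts whose boundaries miss $R$. No light cut survives, and by Claim~\ref{clm:R} no edge of $C$ is contracted. Apply Theorem~\ref{thm:gabow} with $\kappa=2\theta$ to the contracted graph. Extend each tree to $V$ by a spanning forest of the contracted edges.

Every side of $P$ has at least $2\theta$ boundary edges. These numbers sum to $2|C|\le2(k+\eta)\theta$, so every side has at most $2\theta+2\eta\theta$. The average of $|T\cap C|$ is at most $k+\eta$, so some tree $T_0$ has at most $k$ edges in $C$. Guess $T_0$.

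\paragraph{A side has one boundary edge in $T_0$.} Then this side or its complement is a rooted subtree $X$ of $T_0$. We bound the fraction of trees $T$ that fail in each of three ways.
\begin{itemize}
\item By Theorem~\ref{thm:gabow}, $X$ is disconnected in at most an $\eta$ fraction of the trees.
\item Since $|C\setminus\partial X|\le(k-2+\eta)\theta$, the fraction with at least $k-1$ edges of $C\setminus\partial X$ is at most $(k-2+\eta)/(k-1)\le1-1/k$.
\item At most a $1/(4k^2)$ fraction have $|T\cap C|>12k^3$.
\end{itemize}
These fractions sum to less than one. For some tree $T$, therefore, $X$ is connected in $T$, $|\partial_TX|\le12k^3$, and $\partial_TP$ consists of $\partial_TX$ and at most $k-2$ further edges.

For each $T$, output the frame whose family consists of the rooted subtrees of $T_0$ that are connected in $T$ and have at most $12k^3$ boundary edges in $T$. These are found in $\tO(n)$ time by range counting and reporting in the preorder of $T_0$. One of the frames generates $P$.

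\paragraph{Every side has at least two boundary edges in $T_0$.} Then $|T_0\cap C|=k$ and every side has exactly two. Since $T_0$ is connected, these edges arrange the sides in a single cycle. The forest $T_0\setminus C$ has $k+1$ components. So one side consists of two components, and the other sides are connected. By (H4), an edge of $H$ joins these two components. Using Fact~\ref{fact:hash}, guess an edge set $R'$ that contains this edge and avoids $C$, and let $J=T_0\cup R'$.

All sides are connected in $J$, so no edge of $J\cap C$ is a bridge. Contract the bridges of $J$. The result is $2$-edge-connected, and each side of $P$ is a cut with two edges. Contracting its $3$-edge-connected classes takes linear time~\cite{NI92b} and gives a cactus, in which every cut with two edges consists of two edges of one cycle~\cite{DKL76}. An Euler tour of the cactus crosses such a cut exactly twice. List the vertices of $V$ in the order in which the tour first visits their classes. Every side of $P$ is an arc of this cyclic order, which we output. This is outcome 2.

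All constructions in this section take $\tO(m)$ time. Together with Lemma~\ref{lem:list}, this proves Lemma~\ref{lem:structure}.

\section{Searching frames and cyclic orders}\label{sec:search}

\subsection{Frames}

We prove Lemma~\ref{lem:frame}. Let a minimum $k$-cut $P$ be generated by $X_1^*,\dots,X_{k-1}^*$ in the frame $(T,\cL)$.

\paragraph{Labels.} Give the sides distinct labels in $\Gamma=\mathbb Z_2^k$, with label $0$ for the side containing the root. Mark each edge of $\partial_TP$ with the sum of the labels of its ends. The label of a vertex $v$ is then the sum of the marks on the path from the root to $v$, which we call its \emph{root path}. Assign each marked edge to one index $i$ for which it lies in $\partial_TX_i^*$.

A set that is connected in $T$ has a unique highest vertex, its \emph{top}. For each $i$, guess whether $X_i^*$ is a member of $\cL$ or a rooted subtree, and guess the light depth of its top. Let $\cL_i$ be the laminar family of all sets of that kind whose tops have that light depth. Given $\beta_i\in\Gamma$ and a map $\gamma_i$ from the heavy paths of $T$ to $\Gamma$, define for $X\in\cL_i$
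\[
\ell_i(X,v)=\begin{cases}
0&\text{if the root path of $v$ misses $X$,}\\
\beta_i&\text{if $v\in X$,}\\
\gamma_i(\Pi)&\text{if the root path of $v$ leaves $X$ for a vertex of heavy path $\Pi$.}
\end{cases}
\]
The $O(1)$ vertices just below $X_i^*$ are pairwise incomparable in $T$, so they lie on distinct heavy paths. By Fact~\ref{fact:hash}, we can guess $\beta_i$ and $\gamma_i$ so that $\ell_i(X_i^*,v)$ is the sum of the marks assigned to $i$ on the root path of $v$.

Each tuple $(X_1,\dots,X_{k-1})\in\cL_1\times\dots\times\cL_{k-1}$ now defines a labeling $v\mapsto\sum_i\ell_i(X_i,v)$. The tuple of the $X_i^*$ defines the labeling of $P$.

\begin{claim}\label{clm:intervals}
The family $\cL_i$ can be ordered so that, for every $v$, the function $\ell_i(\cdot,v)$ is constant on each of $O(\log n)$ intervals covering $\cL_i$. The order and all these intervals can be computed in $\tO(n)$ time.
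\end{claim}
\begin{proof}
Decompose $\cL_i$ into chains. Choose a vertex in the smallest set of each chain as the \emph{representative} of all its sets. Sort the chains by the preorder positions of their representatives, and list each chain consecutively in increasing order.

Let $d$ be the light depth of the tops. If $v$ has smaller light depth, the function is zero. Otherwise let $\Pi$ be the heavy path of light depth $d$ that meets the root path of $v$. Let $t$ be the top of $\Pi$, and let $p$ be the last vertex of the root path on $\Pi$.

The sets containing $p$ form a path in the containment forest, so they occupy $O(\log n)$ intervals. As these nested sets grow, the point where the root path of $v$ leaves them moves downward. It passes through $O(\log n)$ heavy paths, so the function changes $O(\log n)$ times.

Now consider a set $X\not\ni p$. It meets the root path of $v$ exactly when its top lies on $\Pi$ strictly above $p$, and in that case $\ell_i(X,v)=\gamma_i(\Pi)$. This happens exactly when its representative lies in $T_t\setminus T_p$. Indeed, if the top lies on $\Pi$ above $p$, then $X\subseteq T_t\setminus T_p$, because $X$ is connected and misses $p$. Conversely, every ancestor of light depth $d$ of a vertex in $T_t\setminus T_p$ lies on $\Pi$ above $p$. The set $T_t\setminus T_p$ consists of at most two preorder intervals, which proves the bound.

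Each set is a union of $O(1)$ preorder intervals. Processing the sets by size gives the containment forest, and the smallest set containing each vertex, in $\tO(n)$ time. The changes among the sets containing $p$ are found by binary search on the exit point.
\end{proof}

\paragraph{Boxes.} By Claim~\ref{clm:intervals}, the tuples that give different labels to the ends of an edge $uv$ of $G$ form $O(\log^{k-1}n)$ disjoint boxes. Give these boxes weight $w(uv)$. The total weight at a tuple is the weight of the partition into label classes.

It remains to exclude tuples with fewer than $k$ labels. Every side $S$ of $P$ contains an end of an edge of some $\partial_TX_i^*$. Guess $i$ and the position of that end in a fixed listing of the $O(1)$ ends. This defines a vertex $u_S(X)$ for every $X\in\cL_i$, where we use the root if the position does not exist. For each $X\in\cL_i$, add a penalty larger than $w(E)$ to the tuples in which $X_i=X$ and $u_S(X)$ does not receive the label of $S$. By Claim~\ref{clm:intervals}, this requires $\tO(1)$ boxes for each $X$, and $|\cL_i|\le2n$.

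A tuple without penalty defines a $k$-cut, and the tuple that defines $P$ has no penalty. There are $\tO(m)$ boxes in dimension $k-1$. Theorem~\ref{thm:depth} therefore finds a minimum $k$-cut in $\tO(m^{(k-1)/2})$ time, proving Lemma~\ref{lem:frame}.

\subsection{Cyclic orders}

The \emph{density} of a matrix $M$ at $(i,j)$ is $M[i,j+1]+M[i+1,j]-M[i,j]-M[i+1,j+1]$. The matrix is \emph{Monge} if all densities are nonnegative. Its \emph{core} is the list of its nonzero densities. Its \emph{condensed form} consists of its first row, first column and core.

\begin{theorem}[\cite{GGK25}]\label{thm:monge}
Let two conformable Monge matrices with dimensions at most $N$ and total core size $s$ be given in condensed form. Their $(\min,+)$-product has core size $O(s)$, and its condensed form can be computed in $\tO(N+s)$ time.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:arcs}]
Number the vertices $1,\dots,n$ along the order, and write each edge as $uv$ with $u<v$. A partition into arcs is given by $x_1<\dots<x_k$. The arcs are $[x_i,x_{i+1})$ for $i<k$, together with $[x_k,n]\cup[1,x_1)$. We maximize the weight of the uncut edges. Write $y=x_1$, $x=x_{k-1}$ and $z=x_k$. We will eliminate $z$.

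Guess the level at which $x$ and $z$ lie in sibling dyadic intervals. Restrict $x$ to left intervals of this level whose right sibling meets $[1,n]$. Let $B=B(x)$ be that sibling, clipped to $[1,n]$, and let $b=b(x)$ be its first element.

First set $z=b(x)$. Since $b(x)$ is monotone in $x$, the tuples $(x_1,\dots,x_{k-1})$ that leave a given edge uncut are described by $O(1)$ boxes. Another $O(n)$ penalty boxes enforce $x_1<\dots<x_{k-1}$.

Now move the last breakpoint from $b$ to $z\in B$. In Iverson's notation, the edge $uv$ changes the uncut weight by
\[w(uv)\Bigl([b\le v<z]\,[x\le u]-[b\le v<z]\,[u<y]-[b\le u<z]\Bigr).\]
The first term is the gain of the arc starting at $x$, and the other two are the loss of the last arc. The total change is $-M_1[x,z]-M_2[z,y]$, where
\begin{align*}
M_1[x,z]&=\sum_{uv}w(uv)\Bigl([b\le v<z]\,[u<x]+[b\le u<z]-[b\le v<z]\Bigr),\\
M_2[z,y]&=\sum_{uv}w(uv)\,[b\le v<z]\,[u<y].
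\end{align*}
For fixed $B$, only the $m_B$ edges with an end in $B$ contribute. So $x$ and $y$ can each be compressed to $m_B+1$ intervals. Apart from terms that depend on $z$ alone, each matrix is a nonnegative combination of at most $m_B$ products of nondecreasing indicators. When $z$ is listed in decreasing order, both matrices are therefore Monge, with core size at most $m_B$.

Theorem~\ref{thm:monge} computes $\min_{z\in B}(M_1[x,z]+M_2[z,y])$ in condensed form in $\tO(m_B+|B|)$ time. An entry $M[i,j]$ of any matrix equals $M[1,j]+M[i,1]-M[1,1]$, minus the sum of the densities at $(i',j')$ with $i'<i$ and $j'<j$. Hence the best possible change is a sum of $O(m_B+1)$ weighted rectangle indicators in $(x,y)$. Restrict these rectangles to the values of $x$ with $B(x)=B$, and extend them along the other coordinates.

As $\sum_Bm_B\le2m$, we have $O(m)$ boxes in dimension $k-1$. Theorem~\ref{thm:depth} gives the best $x_1,\dots,x_{k-1}$, and a scan recovers $x_k$.
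\end{proof}

\section{Sparsifier construction}\label{sec:sparsifier}

It remains to prove Lemma~\ref{lem:skeleton}. We first order the vertices so that every small cut consists of few intervals, and then round the weights. The \emph{volume} of a vertex set is the sum of its weighted degrees. We use three known results.

\begin{theorem}[Strong partition lemma of \cite{HLRW24}, with $s_0=\Theta(\delta\log^4N)$]\label{thm:strong}
Let a graph have $N$ vertices, polynomially bounded weights, and weighted degrees at least $\delta$. In near-linear time its vertices can be partitioned into clusters with two properties. The weight between clusters is $O(1/\log N)$ times the total volume. For every cut $X$ of weight at most $1.1\delta$ and every cluster $A$, one of $A\cap X$ and $A\setminus X$ has volume $O(\delta\log^4N)$.
\end{theorem}

\begin{theorem}[\cite{NW61,CQ17}]\label{thm:packing}
In $\tO(m)$ time one can compute a distribution on spanning trees of $G$ in which each edge $e$ appears with probability at most $3w(e)/\lambda$. It is given as a weighted sequence of trees, described by the first tree and $\tO(m)$ edge swaps.
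\end{theorem}

\begin{theorem}[\cite{NI92a}]\label{thm:ni}
Given a weighted graph on $N$ vertices and $\kappa>0$, one can find in near-linear time an edge set $F$ that contains all but $\kappa N$ of the total weight, such that every cut crossed by an edge of $F$ has weight at least $\kappa$.
\end{theorem}

\subsection{Ordering the vertices}

\begin{lemma}\label{lem:order}
In $\tO(m)$ time one can order $V$ so that every cut of weight at most $\alpha\lambda$ separates $O(\log^5n)$ pairs of consecutive vertices.
\end{lemma}
\begin{proof}
We build a tree on $V$ that every such cut crosses $O(\log^5n)$ times, and return its preorder. We proceed in rounds, keeping a set $U$ with one vertex from each component built so far. Initially $U=V$. Once $N=|U|$ is below a sufficiently large constant, we join $U$ by a path and stop.

\emph{A graph on $U$.} For each tree of Theorem~\ref{thm:packing}, an Euler tour with one designated occurrence of each vertex induces a cycle on $U$. Let $G_U$ give each pair of vertices the probability that it is an edge of this cycle. In the Euler tour data structure~\cite{HK99}, an edge swap consists of $O(1)$ splits and concatenations, so it changes $O(1)$ edges of the cycle. Hence $G_U$ has $\tO(m)$ edges and can be computed in $\tO(m)$ time.

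Every vertex of $G_U$ has degree $2$, and every cut has weight at least $2$. A tour traverses each tree edge twice. So a cut $X$ of weight at most $\alpha\lambda$ in $G$ induces weight at most $\delta:=6\alpha$ in $G_U$. Round the weights of $G_U$ down to multiples of $N^{-2}$. The graph stays connected and has total weight at least $N/2$.

\emph{Clusters.} Attach a new leaf to each vertex of $G_U$ by an edge of weight $\delta$. All degrees are now at least $\delta$, and the volume is $O(N)$. Apply Theorem~\ref{thm:strong}, scaling the weights by $N^2$ for the call, and then discard the leaves. Since $N$ is large, the weight between clusters is at most $N/8$. Placing each leaf on the side of its neighbor shows that, in every cluster, one side of $X$ has $O(\log^4n)$ vertices.

Delete the edges between clusters and apply Theorem~\ref{thm:ni} with $\kappa=1/8$. The resulting set $F$ has weight at least $N/4$, so it touches at least $N/4$ vertices. Thus $(U,F)$ has at most $7N/8$ components. Join the vertices of each component by an arbitrary path, add these paths to the tree, and keep one vertex of each component in $U$. There are $O(\log n)$ rounds.

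\emph{Crossings.} If $X$ crosses a new path, it is crossed by an edge of $F$ in the same cluster. It then has weight at least $1/8$ inside that cluster. This happens in at most $8\delta=O(1)$ clusters. In each of them, one side of $X$ has $O(\log^4n)$ vertices, and each vertex lies on at most two new edges. So every round adds $O(\log^4n)$ edges that cross $X$.
\end{proof}

\subsection{Rounding the weights}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
Compute $\lambda$ and the order of Lemma~\ref{lem:order}, and let $K=O(\log^5n)$ be the bound in that lemma. Cap all weights at $\alpha\lambda$. Add a path along the order, with edges of weight $\eps\lambda/(2K)$, and call the new weights $w'$. Every cut $X$ satisfies $w'(\partial X)\ge\min\{w(\partial X),\alpha\lambda\}$. If $w(\partial X)\le\alpha\lambda$, then also $w'(\partial X)\le(1+\eps/2)w(\partial X)$.

Let $W=\eps\lambda/(2KL)$ for a sufficiently large integer $L=\tO(1)$. We obtain $H$ by rounding each $w'(e)/W$ up or down to an integer multiplicity. The path edges need no rounding. Each multiplicity is $\tO(1)$, so $H$ has $\tO(m)$ edges.

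For disjoint dyadic intervals $I,J$ of the order, call the set of edges between $I$ and $J$ a \emph{rectangle}. Each edge lies in $O(\log^2n)$ rectangles. Under independent unbiased rounding, Chernoff bounds and a union bound show that, with probability at least $1/2$, every rectangle $A$ receives a total multiplicity $H(A)$ with
\[|W\cdot H(A)-w'(A)|\le(\eps/8)\,w'(A)+O(W\log n).\]
The method of pessimistic estimators~\cite{Rag88} finds such a rounding deterministically. The estimator has two exponential terms for each nonempty rectangle, and fixing one edge changes $O(\log^2n)$ terms. The time is therefore $\tO(m)$.

Let $K'=2\alpha K/\eps$. A cut that separates more than $K'$ consecutive pairs has $w$-weight above $\alpha\lambda$, so it needs only the lower bound, which the path alone supplies. The boundary of any other cut $X$ is a disjoint union of $O(K'^2\log^2n)$ rectangles. Its rounding error is at most
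\[(\eps/8)\,w'(\partial X)+O(WK'^2\log^3n)\le(\eps/8)\,w'(\partial X)+\eps\lambda/8\]
by the choice of $L$. Both inequalities of the lemma follow.
\end{proof}

\end{document}
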